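\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\done}{$\blacksquare$\medskip}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\def\Re{{\rm Re\,}}
\def\Im{{\rm Im\,}}
\def\bar{\overline}
\def\area{{\rm Area}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{Squeezing and non-squeezing\\ for Hamiltonian PDEs on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Abstract. We show that Gromov's Non-Squeezing Theorem can fail for a Hamiltonian PDE. The example is a semilinear hyperbolic system on the circle with smooth coefficients and a quadratic nonlinearity, globally well posed in $L^2$. In the opposite direction, we prove non-squeezing for the periodic Schr\"odinger equation with any Hamiltonian nonlinearity of degree at most three, as long as the solutions stay uniformly bounded. This case was left open by Bourgain in 1995. The proof constructs $J$-complex discs in Hilbert space, with a count modulo 2 in place of compactness.
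\bigskip

MSC: 37K06, 53D05, 35Q55, 35L60, 32Q65.

Key words: Hamiltonian PDE, symplectic non-squeezing, $J$-complex disc, nonlinear Schr\"odinger equation.

\section{Introduction}

We answer two questions about Gromov's Non-Squeezing Theorem \cite{Gr} for Hamiltonian PDEs. The first goes back to the work of Kuksin \cite{Ku}. If such an equation is well posed in its symplectic phase space, must its flow be non-squeezing? We show that the answer is no. The second concerns the Schr\"odinger equation on the circle with a general cubic Hamiltonian nonlinearity. We show that its flow is non-squeezing on every ball whose evolution stays bounded.

Kuksin proved non-squeezing for compact perturbations of linear flows. Many equations outside that class have since been treated by finite-dimensional approximation, see \cite{B2,CKSTT,Ho,KVZ,Me,Nt}. There are also intrinsic results. Abbondandolo and Majer \cite{AM} deal with convex images of a ball. Sukhov and Tumanov \cite{ST2} extend their Beltrami equation method \cite{ST1} to maps that are regular in a Hilbert scale. Further work is listed in \cite{Ab}, where Abbondandolo constructs a smooth symplectomorphism of Hilbert space that does squeeze a ball. His map has unbounded derivative on the ball and does not come from a PDE. To our knowledge, no local equation with a squeezing flow was known.

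In our example one wave crosses another and records how much mass it has met so far. This lets the equation exchange two components of the second wave a small portion of mass at a time. We use such exchanges to build an isotopy along which the mass of one component never drops much below its initial value, and finally grows by a large amount. An isotopy of this kind can drain a Fourier mode. The last step adapts the way Eliashberg, Kim and Polterovich \cite{EKP} derive contact squeezing from positive loops. Exchanges controlled by partial sums of the mass also occur in \cite{Ab}. The passage to a PDE uses Lie brackets as in control theory, cf.\ \cite{AS,LK}.

For the Schr\"odinger equation, Bourgain \cite{B2} proved non-squeezing when the potential energy density is $a(t,x)|u|^2+b(t,x)|u|^4$. For a general polynomial of degree four he obtained weaker statements \cite{B3}. Small balls are covered in \cite{AM}, where the general case is recorded as open. The difficulty is that arbitrarily high modes act on the low ones through their mass, which is not conserved. We follow the scheme of \cite{ST1}, but the compactness needed for the Schauder principle is absent. Our main idea here is that a bounded sequence of Fourier coefficients has gaps, and the signs of all coefficients beyond a gap can be reversed. In a truncated problem, the $J$-complex discs that feel the truncation then cancel in pairs. A remaining disc solves the original problem.

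\section{Notation and terminology}

We write $\T=\R/\Z$, and $\D$ is the unit disc in $\C$. Let $\cH$ be a separable complex Hilbert space with the symplectic form $\omega(a,b)=\Re\<ia,b\>$. The flow of a real function $H$ is given by $i\dot v=\partial H/\partial\bar v$. A {\it symplectomorphism} is a $C^1$-diffeomorphism of $\cH$ preserving $\omega$. We call a map {\it regular} if it is smooth and its derivatives of all orders are bounded on bounded sets.

Let $\B=\B(v^0,r)$ be the open ball with center $v^0$ and radius $r$. A map $\Phi:\B\to\cH$ is {\it non-squeezing} if
\begin{equation}\label{NS}
\sup_{v\in\B}|\<\Phi(v),e\>-z_*|\ge r
\end{equation}
for every unit vector $e\in\cH$ and every $z_*\in\C$.

Let $\Phi$ be a symplectomorphism with $\|d\Phi\|\le C$. Put $g(Z)=d\Phi\,d\Phi^*$, where $d\Phi$ is taken at $\Phi^{-1}(Z)$ and the star is the real adjoint. Since $d\Phi^{-1}=-i\,d\Phi^*\,i$, we have $C^{-2}\le g\le C^2$, and the almost complex structure $J=d\Phi\,i\,d\Phi^{-1}$ equals $gi$. A map $Z:\D\to\cH$ of the variable $\zeta=x+iy$ is a {\it $J$-complex disc} if $Z_x=-J(Z)Z_y$, that is, if $\Phi^{-1}\circ Z$ is holomorphic. Equivalently,
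\begin{equation}\label{CR}
Z_{\bar\zeta}=A(Z)Z_\zeta ,
\end{equation}
where $A=(g-1)(g+1)^{-1}$. The operator $A(Z)$ is real linear, and $\sup\|A\|<1$. We put
$$
\area(Z)=\int_\D Z^*\omega=\int_\D(\|Z_\zeta\|^2-\|Z_{\bar\zeta}\|^2)\,dx\,dy .
$$

Fix an orthonormal basis of $\cH$ and write $Z=(z,w)$, where $z$ is the first coordinate. A {\it reflection system} is an infinite sequence of pairs $(\sigma_j,D_j)$ of real diagonal operators with the following properties:
\begin{itemize}
\item $\sigma_j^2=I$, and the fixed space $V_j$ of $\sigma_j$ is finite-dimensional and contains the $z$-axis;
\item $D_j$ vanishes on the $z$-axis, and $\sum_j\|D_jZ\|^2\le C_0^2\|Z\|^2$ for some $C_0>0$.
\end{itemize}
We put $U_j=\{Z:\|D_jZ\|<1\}$. One should think of $U_j$ as the set of sequences with a gap at the $j$-th scale.

\section{Results}

Consider the following system on $\T$ for $u=(u_1,u_2)\in\C^2$ and $v\in\C$:
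\begin{equation}\label{sys}
\left\{
\begin{aligned}
i\left(u_t+Cu_x+\tfrac12C_xu\right)&=(M_0+M_1\Re v+M_2\Im v)\,u,\\
i(v_t+v_x)&=\tfrac12\<M_1u,u\>+\tfrac i2\<M_2u,u\>.
\end{aligned}\right.
\end{equation}
Here $C={\rm diag}(0,c)$ with $c(t,x)$ real, the $M_j(t,x)$ are Hermitian $2\times2$ matrices, and the brackets denote the product in $\C^2$. This is a semilinear symmetric hyperbolic system. It is Hamiltonian in $L^2(\T,\C^3)$, with the Hamiltonian
$$
\int_\T\Big(\Im(c\,\bar u_2\,\partial_xu_2+\bar v\,\partial_xv)+\<(M_0+M_1\Re v+M_2\Im v)u,u\>\Big)dx .
$$
Our first main result says that its flow can squeeze.

\begin{thm}\label{ThSq}
For all $r,R>0$ there are coefficients $c,M_0,M_1,M_2$ of class $C^\infty_0(\R\times\T)$, a time $T>0$, and a ball $\B\subset L^2(\T,\C^3)$ of radius $r$ with the following properties.
\begin{itemize}
\item[(i)] For all initial data in $L^2$ the system (\ref{sys}) has a unique solution in $C(\R,L^2)$. The time $T$ map is a regular symplectomorphism with a regular inverse.
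\item[(ii)] Every solution with initial data in $\B$ satisfies $\left|\int_\T v(T,x)\,dx\right|<R$.
\end{itemize}
\end{thm}

Now consider the scalar equation
\begin{equation}\label{NLS}
iu_t+u_{xx}=\partial_{\bar u}F(t,x,u),\qquad x\in\T,
\end{equation}
where $F$ is a real-valued polynomial in $u,\bar u$ of degree at most 4 whose coefficients are smooth in $(t,x)$. Bourgain \cite{B1,B3} proved that it is locally well posed in $L^2(\T)$. We always mean the solutions given by his construction, which is recalled in Section \ref{SecNLS}. Our second main result is

\begin{thm}\label{ThNLS}
Let $\B\subset L^2(\T)$ be a ball and $T>0$. Suppose that the solutions of (\ref{NLS}) with initial data in $\B$ exist on $[0,T]$ and are uniformly bounded in $L^2$ there. Then the map $u(0)\mapsto u(T)$ is non-squeezing on $\B$.
\end{thm}

Solutions of (\ref{NLS}) may blow up, so some hypothesis on them is needed. For any given ball, ours holds when $T$ is small. It holds for all $T$ if the equation has an a priori bound in $L^2$. Theorem \ref{ThNLS} rests on the following existence theorem. Let $\Delta$ be the open triangle with vertices $-1,1,i$, which has area 1, and let $\Sigma=\{(z,w)\in\cH:z\in\Delta\}$.

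\begin{thm}\label{ThDiscs}
Let $(\sigma_j,D_j)$ be a reflection system. Let $A(Z)$, $Z\in\cH$, be a norm continuous family of real linear operators such that $\|A\|\le a<1$ and
\begin{equation}\label{sym}
A(\sigma_jZ)=\sigma_jA(Z)\sigma_j\quad\text{for } Z\in U_j .
\end{equation}
Let $Z^0\in\Sigma\cap\bigcap_jV_j$. Then for some $j$ and some $p>2$ the equation (\ref{CR}) has a solution $Z\in W^{1,p}(\D,V_j)$ with $Z^0\in Z(\D)$, $Z(b\D)\cap\Sigma=\emptyset$, and $\area(Z)=1$.
\end{thm}

\begin{cor}\label{CorNS}
Let $(\sigma_j,D_j)$ be a reflection system, and let $\Phi$ be a symplectomorphism with bounded derivative. Suppose that for every $j$ we have $\Phi(v^0)\in V_j$, and $\Phi^{-1}\sigma_j=\sigma_j\Phi^{-1}$ on $U_j$. Then (\ref{NS}) holds for all $r$ and $z_*$ if $e$ is the first basis vector.
\end{cor}

\proof This is Gromov's argument in the form of \cite{ST1}. Suppose the supremum in (\ref{NS}) is $R<r$. Choose $s$ with $\pi R^2<s^2<\pi r^2$, and a compactly supported area-preserving diffeomorphism $\psi$ of $\C$ taking the disc $|z-z_*|\le R$ into $s\Delta$. The map $\psi\times I$ commutes with $\sigma_j$ and preserves $U_j$ and $V_j$. After composing with it and rescaling, we may assume that $\Phi(\B)\subset\Sigma$ and $\pi r^2>1$.

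The operator $A$ associated with $\Phi$ satisfies (\ref{sym}). Let $Z$ be the disc through $\Phi(v^0)$ given by Theorem \ref{ThDiscs}. Then $f=\Phi^{-1}\circ Z-v^0$ is holomorphic in $\D$ and continuous in $\bar\D$. It has a zero, and $\|f\|\ge r$ on $b\D$. After a M\"obius transformation $f=\sum_{n\ge1}f_n\zeta^n$, so
$$
1=\area(f)=\pi\sum n\|f_n\|^2\ge\pi\sum\|f_n\|^2\ge\pi r^2,
$$
a contradiction. \done

Theorem \ref{ThSq} is proved in Sections \ref{SecMass} and \ref{SecReal}, Theorem \ref{ThDiscs} in Sections \ref{SecFix} and \ref{SecDisc}, and Theorem \ref{ThNLS} in Section \ref{SecNLS}.

\section{Transfer of mass}\label{SecMass}

We first construct a squeezing flow in the space $\cX=\C\times L^2(\T,\C^2)$ of pairs $(z,u)$. Later $z$ will be the mean value of $v$. We identify $\T$ with $[0,1]$. Fix $\kappa\in C_0^\infty(0,1)$ with $0\le\kappa\le1$ and $\kappa=1$ on $[0.1,0.9]$. Put
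$$
N(u)=\int_0^1|u_1|^2,\qquad m_u(x)=\int_0^x\kappa|u|^2 .
$$
Fix a real linear form $\ell$ on $\C$. For a smooth Hermitian matrix function $B(l,m,x)$ put
$$
H_B(z,u)=\int_0^1\<B(\ell(z),m_u(x),x)\,u(x),u(x)\>\,dx .
$$
This function is regular because $u\mapsto m_u$ is a bounded quadratic map into $C[0,1]$. Along its flow $\ell(z)$ is constant and
$$
i\dot u=Bu+\varphi u,\qquad \varphi(x)=\kappa(x)\int_x^1\<(\partial_mB)u,u\>\in\R .
$$
Hence $|u(x)|$ and $m_u(x)$ are constant. The flow is therefore complete and regular, and it multiplies $u(x)$ by $e^{-itB}$ and by a scalar of modulus one. It also follows that, for the same $\ell$,
\begin{equation}\label{bracket}
\text{the derivative of $H_{B'}$ along the flow of $H_B$ is $H_{i[B,B']}$.}
\end{equation}

Let $b(x)$ be a smooth vector field, positive on $(0.2,0.9)$ and zero elsewhere. We take it so large that its time one map $g$ satisfies $g(0.3)\ge0.6$. Define the unitary operator
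$$
Gu=(u_1,\sqrt{g'}\;u_2\circ g).
$$
Since $g(x)\ge x$ and $\kappa\circ g=\kappa$, we have
\begin{equation}\label{inter}
m_u(x)\le m_{Gu}(x)\le m_u(g(x)).
\end{equation}

Choose smooth functions $\alpha,\tilde\alpha$ with values in $[0,1]$ that coincide on $[0,0.2]$ and satisfy
\begin{align*}
&\alpha=1\ \text{on}\ [0.2,0.5], && {\rm supp}\,\alpha\subset[0.1,0.6],\\
&\tilde\alpha=1\ \text{on}\ [0.2,0.3], && {\rm supp}\,\tilde\alpha\subset[0.1,0.4].
\end{align*}
Put $I_0=[0.4,0.5]$. Fix $\epsilon>0$ and a smooth function $\lambda:\R\to[0,\pi/2]$ equal to $0$ on $(-\infty,0]$ and to $\pi/2$ on $[\epsilon,\infty)$. Let
$$
L=\begin{pmatrix}0&-i\\ i&0\end{pmatrix},\qquad
h_s=H_{\alpha(x)\lambda(s-m)L},\qquad
\tilde h_s=H_{\tilde\alpha(x)\lambda(s-m)L}\circ G .
$$
Denote by $\Theta_s$ and $\tilde\Theta_s$ the time one maps of $h_s$ and $\tilde h_s$. They act on $u$ only and preserve $\|u\|$. The matrix $e^{-i\vartheta L}$ is the rotation by the angle $\vartheta$, so $\Theta_s$ exchanges $|u_1|$ and $|u_2|$ where $\alpha=1$ and $m_u\le s-\epsilon$. Put
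$$
\Psi_s=\tilde\Theta_s\circ\Theta_s^{-1},\qquad s\ge0 .
$$
Note that $\Psi_0$ is the identity.

\begin{lemma}\label{LemMono}
For all $s$ and $u$ we have $N(\Psi_su)\ge N(u)-\epsilon$. If $s\ge\|u\|^2+\epsilon$, then
$$
N(\Psi_su)\ge N(u)+\int_{I_0}|(\Psi_su)_1|^2 .
$$
\end{lemma}

\proof Replacing $u$ by $\Theta_su$, we have to compare
\begin{align*}
N(\Theta_su)&=\int|u_1\cos\vartheta-u_2\sin\vartheta|^2, &\vartheta&=\alpha\,\lambda(s-m_u),\\
N(\tilde\Theta_su)&=\int|u_1\cos\tilde\vartheta-(Gu)_2\sin\tilde\vartheta|^2, &\tilde\vartheta&=\tilde\alpha\,\lambda(s-m_{Gu}).
\end{align*}
The integrands coincide on $[0,0.2]$. From now on all sets lie in $(0.2,1]$. Over this interval the first integral is at most
$$
\int_{\{\vartheta\ne\pi/2\}}|u_1|^2+\int_{\{\vartheta\ne0\}}|u_2|^2,
$$
and the second is at least
$$
\int_{\{\tilde\vartheta=0\}}|u_1|^2+\int_{g(\{\tilde\vartheta=\pi/2\})}|u_2|^2 .
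$$
Let $\Omega=\{x\le0.6:\ s-\epsilon<m_u(x)<s\}$. Since $\kappa=1$ on $\Omega$, we have $\int_\Omega|u|^2\le\epsilon$.

Suppose that $\vartheta(x)\ne\pi/2$ and $\tilde\vartheta(x)\ne0$. The second condition and (\ref{inter}) give $x<0.4$ and $m_u(x)<s$. Then $\alpha(x)=1$, and the first condition gives $m_u(x)>s-\epsilon$. So $x\in\Omega$.

Suppose that $y=g(x)$, $\vartheta(y)\ne0$ and $\tilde\vartheta(x)\ne\pi/2$. Then $y<0.6$ and $m_u(y)<s$. Hence $x<0.3$ and $\tilde\alpha(x)=1$, so $m_u(y)\ge m_{Gu}(x)>s-\epsilon$. So $y\in\Omega$.

It follows that $N(\Theta_su)-N(\tilde\Theta_su)\le\int_\Omega|u|^2\le\epsilon$.

If $s\ge\|u\|^2+\epsilon$, then $\Omega$ is empty, while $\vartheta=\pi/2$ and $\tilde\vartheta=0$ on $I_0$. The lower bound above then exceeds the upper bound by at least $\int_{I_0}|u_1|^2=\int_{I_0}|(\tilde\Theta_su)_1|^2$. \done

By (\ref{bracket}) the functions $h_s$ Poisson commute. Hence the path $\Theta_s^{\pm1}$ is generated by $\pm\partial_sh_s$, and similarly for $\tilde\Theta_s$. Thus $\Psi_s$ is the flow of the time-dependent Hamiltonian
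\begin{equation}\label{ks}
k_s=\partial_s\tilde h_s-(\partial_sh_s)\circ\tilde\Theta_s^{-1}.
\end{equation}
We now couple it to $z$. Let $\chi$ be a smooth function equal to $0$ near $0$ and to $1$ on $[\epsilon,\infty)$. Put $\rho_\theta u=(e^{i\theta}u_1,u_2)$ and
$$
K_s(z,u)=\chi(|z|^2)\,k_s(\rho_{\arg z}u).
$$
This function is regular in $(s,z,u)$. It is invariant under $u\mapsto e^{i\theta}u$ and under $(z,u)\mapsto(e^{-i\theta}z,\rho_\theta u)$. Therefore its flow preserves $\|u\|$ and $|z|^2-N(u)$. In particular, the flow is complete, and trajectories starting in a bounded set stay in a bounded set.

\begin{prop}\label{PropSq}
Let $u^0=(u_1^0,0)$ be supported in $I_0$ and have norm $2r$. Put $S=9r^2+\epsilon$. If a trajectory of $K_s$ satisfies $|z(S)|<r$ and $\|u(S)-u^0\|<r$, then $|z(0)|^2<3\epsilon$.
\end{prop}

\proof Suppose that $|z(0)|^2\ge3\epsilon$. In the region $|z|^2>\epsilon$ the function $K_s$ does not depend on $|z|$. As long as the trajectory stays there, $\theta=\arg z$ is constant, and therefore $\rho_\theta u(s)=\Psi_s(\rho_\theta u(0))$. By Lemma \ref{LemMono},
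$$
|z(s)|^2=|z(0)|^2+N(u(s))-N(u(0))\ge2\epsilon .
$$
So the trajectory never leaves that region. Since $\|u\|<3r$, the second part of the lemma gives
$$
r^2>|z(S)|^2\ge\int_{I_0}|u_1(S)|^2>(2r-r)^2,
$$
which is impossible. \done

\section{Realization by a local equation}\label{SecReal}

We now approximate the flow of $K_s$ by flows of (\ref{sys}). Write $v=z+v'$, where $z=\int_\T v$. Fix a non-negative $\beta\in C_0^\infty(0,2)$ with $\sum_{k\in\Z}\beta(t+k)=1$. Then $\int\beta=1$. Put
$$
\gamma_1=\int\beta^2,\qquad \gamma_2=\int\beta(t)\sum_{k\ge1}\beta(t-k)\,dt,
$$
so that $\gamma_1>0$ and $\gamma_1+2\gamma_2=1$.

We use three kinds of {\it moves}. Each is the flow of (\ref{sys}) over $0\le t\le3$, and the coefficients that are not mentioned are zero.
\begin{itemize}
\item[(a)] Let $M_0=\beta(t)B(x)$. This fixes $v$ and multiplies $u$ by $e^{-iB}$.
\item[(b)] Let $c=\mp\beta(t)b(x)$. This fixes $v$ and applies $G^{\pm1}$ to $u$.
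\item[(c)] Let $M_j=\beta(t-x)B_j(x)$ for $j=1,2$ and $0\le x\le1$. Here $B_1,B_2$ are smooth Hermitian matrix functions with compact support in $(0,1)$, and $B_1(x)B_2(x)=B_2(x)B_1(x)$. We denote this move by $P(B_1,B_2)$.
\end{itemize}

The system in (c) can be solved explicitly. Consider a solution in $C([0,3],L^2)$. For almost every $x$ the first equation is a linear ODE in $t$ with integrable coefficients. Since $B_1$ and $B_2$ commute, the functions $q_j=\<B_ju,u\>\in L^1(\T)$ do not depend on $t$. Put
$$
Q_j(x)=\int_0^xq_j,\qquad Q=\tfrac12(Q_2-iQ_1).
$$
The second equation becomes $v_t+v_x=\beta(t-x)Q'(x)$, whence
$$
v(t,x)=v(0,x-t)+\beta(t-x)Q(x)+\sum_{k\ge1}\beta(t-x-k)\,Q(1).
$$
Then
$$
u(t,x)=\exp\Big(-i\int_0^t\beta(t'-x)\,(B_1\Re v+B_2\Im v)(t',x)\,dt'\Big)u(0,x).
$$
Conversely, these formulas define a solution for all data in $L^2$. At $t=3$ the component $v'$ returns to its initial value, and
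\begin{equation}\label{pass}
\begin{gathered}
z\mapsto z+Q(1),\qquad u\mapsto e^{-i(B_1\Re\xi+B_2\Im\xi)}u,\\
\xi(x)=z+\gamma_1Q(x)+\gamma_2Q(1).
\end{gathered}
\end{equation}
Thus we can regard all moves as maps of $\cX$.

\begin{lemma}\label{LemMoves}
\begin{itemize}
\item[(i)] If $\ell(z)=a_1\Re z+a_2\Im z$, then $P(a_1B,a_2B)$ is the time one map of $\ell(z)\int\<Bu,u\>$.
\item[(ii)] The composition $P(0,-B_2)\circ P(-B_1,0)\circ P(B_1,B_2)$ is the time one map of
\begin{equation}\label{ordered}
-\frac{\gamma_1}2\int_0^1Q_1q_2-\frac{\gamma_2}2\,Q_1(1)Q_2(1).
\end{equation}
\end{itemize}
\end{lemma}

\proof In (i) we have $\ell(Q)=0$, and the claim follows from (\ref{pass}).

In (ii) all three moves preserve $q_1$ and $q_2$, and the three shifts of $z$ add up to zero. The second and third moves add $-B_1(\Re z+\frac12Q_2(1))$ and $-B_2\Im z$ to the matrix $B_1\Re\xi+B_2\Im\xi$ in (\ref{pass}). Since $\gamma_1+2\gamma_2=1$, the sum is
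$$
-\tfrac12B_1\Big(\gamma_1\int_x^1q_2+\gamma_2Q_2(1)\Big)-\tfrac12B_2\Big(\gamma_1Q_1(x)+\gamma_2Q_1(1)\Big).
$$
This matrix applied to $u$ is the derivative of (\ref{ordered}) with respect to $\bar u$, and the matrix is constant along the flow of (\ref{ordered}). \done

In particular, every move is a regular symplectomorphism with a regular inverse. Let $\cG$ be the set of finite compositions of moves. The coefficients of a move vanish near $t=0$ and $t=3$, so we can place several moves one after another and extend the coefficients by zero. Hence every member of $\cG$, extended by the identity in $v'$, is the time $T$ map of a system (\ref{sys}) satisfying Theorem \ref{ThSq}(i).

We call a map {\it attainable on a set} if it is a uniform limit of members of $\cG$ on that set. A regular Hamiltonian is {\it attainable} if on every bounded set its flow is attainable for all sufficiently small positive and negative times.

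\begin{lemma}\label{LemLie}
\begin{itemize}
\item[(i)] Attainable Hamiltonians form a Lie algebra. A regular function is attainable if it is a $C^1$-limit of attainable ones, uniformly on bounded sets.
\item[(ii)] Let $\Theta$ be a symplectomorphism such that $\Theta^{\pm1}$ are regular and attainable on bounded sets. If $H$ is attainable, then so is $H\circ\Theta$.
\item[(iii)] Let $H_s$ be attainable for each $s\in[0,S]$ and regular in all variables. If the trajectories starting in a set stay in a bounded set for $0\le s\le S$, then the time $S$ map is attainable on that set.
\end{itemize}
\end{lemma}

\proof Suppose that $\phi_1$ is attainable on a set, and $\phi_2$ is attainable and Lipschitz on a uniform neighborhood of its image. Then $\phi_2\circ\phi_1$ is attainable on that set. This proves (ii).

Let $X$ be a regular vector field with the following property: for every bounded set, every $\delta>0$ and all sufficiently small $t>0$, some member of $\cG$ is within $\delta t$ of ${\rm id}+tX$ on that set. Iterate such a map $n$ times, with $nt$ fixed. As in Euler's method, Gronwall's inequality shows that the result is within $O(\delta+t)$ of the flow of $X$, as long as the latter stays bounded. So the flow of $X$ is attainable.

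We apply this remark to the product of two flows at time $t$, to their commutator at time $\sqrt t$, and to the flow of a nearby Hamiltonian. This proves (i). The same remark gives (iii) when $H_s$ is independent of $s$. The general case follows by a piecewise constant approximation in $s$. \done

\begin{lemma}\label{LemK}
Every $K_s$ is attainable.
\end{lemma}

\proof Let $B(x)$ be Hermitian, smooth, and compactly supported in $(0,1)$. The move (a) shows that $H_B$ is attainable, and Lemma \ref{LemMoves}(i) shows the same for $H_{lB}$. Apply Lemma \ref{LemMoves}(ii) with $B_1=\kappa I$ and $B_2$ a multiple of $B$, so that $Q_1=m_u$. We see that $\gamma_1H_{mB}+\gamma_2m_u(1)H_B$ is attainable. The product $m_u(1)H_B$ is a constant multiple of the Poisson bracket of $(\Re z)H_{\kappa I}$ and $(\Im z)H_B$, so it is attainable too. Hence $H_{mB}$ is attainable.

Every constant traceless Hermitian $2\times2$ matrix has the form $i[L',L'']$ with $L',L''$ of the same kind. By (\ref{bracket}) and induction on $j+k$, the Hamiltonian $H_{l^jm^ka(x)L'}$ is attainable for all $j,k\ge0$, all real $a\in C_0^\infty(0,1)$, and all such $L'$. The form $\ell$ is arbitrary, and powers of linear forms span all polynomials on $\R^2$. By the Weierstrass theorem and Lemma \ref{LemLie}(i), the function
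$$
f(z)\int_0^1a(x)\,\psi(m_u(x))\,\<Lu,u\>\,dx
$$
is attainable for all smooth real $f$ and $\psi$.

In particular, $\tilde\Theta_s^{\pm1}$ are attainable on bounded sets. The maps $G^{\pm1}$ and $\rho_\theta$ are moves. By (\ref{ks}) and Lemma \ref{LemLie}(ii), the function $f(z)k_s(\rho_\theta u)$ is attainable for all $f$ and $\theta$.

Finally, let $\delta_n$ be a smooth approximate identity on $\R/2\pi\Z$. The functions
$$
\int_0^{2\pi}\chi(|z|^2)\,\delta_n(\arg z-\theta)\,k_s(\rho_\theta u)\,d\theta
$$
tend to $K_s$ in $C^1$ on bounded sets. Each of them is a limit of its Riemann sums in the same sense, and the sums are attainable. \done

To finish the proof of Theorem \ref{ThSq}, take $\epsilon=R^2/12$ and $u^0$, $S$ as in Proposition \ref{PropSq}. The backward flow of $K_s$ from $s=S$ to $s=0$ takes the set $\{|z|<r,\ \|u-u^0\|<r\}$ into $\{|z|<R/2\}$. By Lemmas \ref{LemLie}(iii) and \ref{LemK}, some member of $\cG$ takes this set into $\{|z|<R\}$. The corresponding system (\ref{sys}) and the ball of radius $r$ centered at $(u^0,0)$ have the required properties.

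\section{Fixed points and reflections}\label{SecFix}

We turn to the positive results. The next lemma replaces the Schauder principle. It is a parity argument in the spirit of Borsuk's theorem, but each symmetry is required only on a part of the space.

\begin{lemma}\label{LemFix}
Let $E$ be a real Banach space, and let $\cF:E\to E$ be continuous with relatively compact image. Let $\Gamma$ be the group generated by commuting linear isometric involutions $\sigma_1,\dots,\sigma_n$. Let $\cU_1,\dots,\cU_n$ be $\Gamma$-invariant open sets covering the fixed points of $\cF$, and suppose that $\cF\sigma_j=\sigma_j\cF$ on $\cU_j$. Then for some $j$ there is $x\in\cU_j$ with $\cF(x)=x=\sigma_jx$.
\end{lemma}

\proof Suppose not. The fixed point set is compact, so for small $\epsilon>0$ it is covered by the $\Gamma$-invariant open sets
$$
O_j=\{x:\ {\rm dist}(x,E\setminus\cU_j)>\epsilon,\ \sigma_jx\ne x\}.
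$$
By compactness again, there is $\delta>0$ such that $\|x-\cF(x)\|<3\delta$ implies $x\in\bigcup O_j$.

Averaging a Schauder projection over $\Gamma$, we get a continuous equivariant map $\Pi$ from the compact set $\Gamma\,\bar{\cF(E)}$ to a finite-dimensional invariant subspace $E_0$, with $\|\Pi x-x\|<\delta$. Put $f=\Pi\cF|_{E_0}$. Let $\B_0\subset E_0$ be an open ball centered at 0 that contains the closure of $f(E_0)$.

In a suitable basis of $E_0$ the group $\Gamma$ acts by changing the signs of coordinates. The barycentric subdivision of a cubical grid is then an invariant triangulation. Let $f_1$ be the piecewise affine map that agrees with $f$ at the vertices. We take the mesh less than $\epsilon$, and so small that $\|f_1-f\|<\delta$ on $\B_0$. A simplex meeting $O_j$ has all its vertices in $\cU_j$. Hence $f_1\sigma_j=\sigma_jf_1$ on $O_j\cap E_0$.

Choose $\mu\in(0,1)$ so that $(1-\mu)\sup\|f_1\|<\delta$, and $1/\mu$ is not an eigenvalue of the linear part of $f_1$ on any top-dimensional simplex meeting $\B_0$. Then $\mu f_1$ has finitely many fixed points. They lie in $\B_0\cap\bigcup O_j$, and the sum of their indices is 1.

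For a fixed point $x$, let $\Gamma(x)$ be the group generated by those $\sigma_j$ for which $x\in O_j$. The intersection of these $O_j$ is an invariant open set on which $\mu f_1$ commutes with $\Gamma(x)$. Hence the orbit $\Gamma(x)x$ consists of fixed points of the same index. Since $\Gamma(y)=\Gamma(x)$ for every $y$ in this orbit, such orbits partition the fixed point set. The cardinality of an orbit is a power of 2, and it is not 1 by the definition of $O_j$. So the sum of the indices is even, a contradiction. \done

\section{Construction of the disc}\label{SecDisc}

We prove Theorem \ref{ThDiscs}. The operators and the map $\cF$ below are those of \cite{ST1}. The new point is the use of Lemma \ref{LemFix}.

Let $\phi:\D\to\Delta$ be the conformal map fixing $\pm1$ and $i$. For $2<p<8/3$ we have $\phi\in W^{1,p}(\D)$, and there are bounded real linear operators $T_1,T_2:L^p(\D)\to W^{1,p}(\D)$ with the following properties \cite[Section 4]{ST1}, \cite[Section 4]{ST2}.
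\begin{itemize}
\item[(T1)] $\partial_{\bar\zeta}T_kf=f$ and $\|\partial_\zeta T_kf\|_{L^2}=\|f\|_{L^2}$.
\item[(T2)] If $\zeta\in b\D$ and $\phi(\zeta)$ lies on a side of $\Delta$, then $T_2f(\zeta)$ is parallel to that side or is zero.
\item[(T3)] The operator ${\bf T}=(T_2,T_1,T_1,\dots)$, acting coordinatewise, is bounded from $L^p(\D,\cH)$ to $W^{1,p}(\D,\cH)$. The norm of ${\bf S}=\partial_\zeta{\bf T}$ in $L^p(\D,\cH)$ tends to 1 as $p\searrow2$.
\end{itemize}

Fix $p$ with $a\|{\bf S}\|<1$. Let $P_d$ be the projection onto the span $\C^d$ of the first $d$ basis vectors, where $d$ is so large that $Z^0=(z^0,w^0)\in\C^d$. For $Z\in C(\bar\D,\C^d)$ the equation
\begin{equation}\label{inteq}
Y=P_dA(Z)\big({\bf S}Y+(\phi',0)\big)
\end{equation}
has a unique solution $Y\in L^p(\D,\C^d)$. It depends continuously on $Z$, and $\|Y\|_{L^p}\le a\|\phi'\|_{L^p}/(1-a\|{\bf S}\|)$. Write $Y=(Y_1,Y')$, where $Y_1$ is the first coordinate.

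Let $\Lambda:\C\to\bar\D$ be the retraction onto $\bar\Delta$ along the rays from $z^0$, followed by $\phi^{-1}$. For $\tau\in\C$, let $\hat\tau$ be the nearest point of $\bar\D$. On $E=C(\bar\D,\C^d)\times\C$ define $\cF(Z,\tau)=((\tilde z,\tilde w),\tilde\tau)$ by
$$
\tilde z=T_2Y_1+\phi,\qquad
\tilde w=T_1Y'-T_1Y'(\hat\tau)+w^0,\qquad
\tilde\tau=\Lambda(z^0-T_2Y_1(\hat\tau)).
$$
The map $\cF$ is continuous. By Morrey's inequality, the $C^{1-2/p}$-norm of $(\tilde z,\tilde w)$ is at most a constant $C_1$ independent of $d$. In particular, $\cF(E)$ is relatively compact.

\begin{lemma}\label{LemGap}
There is $n$, independent of $d$, such that every map $Z$ with $C^{1-2/p}$-norm at most $C_1$ satisfies $Z(\bar\D)\subset U_j$ for some $j\le n$.
\end{lemma}

\proof Choose $\zeta_1,\dots,\zeta_q\in\D$ so that for every such $Z$, each value $Z(\zeta)$ is within $1/(2C_0)$ of some $Z(\zeta_k)$. We have $\sum_j\sum_k\|D_jZ(\zeta_k)\|^2\le qC_0^2C_1^2$. If $n>4qC_0^2C_1^2$, then for some $j\le n$ all the numbers $\|D_jZ(\zeta_k)\|$ are less than $1/2$. It remains to use $\|D_j\|\le C_0$. \done

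Now fix $d$ so large that $V_1,\dots,V_n\subset\C^d$. Let $\sigma_j$ act on the first factor of $E$, and put $\cU_j=\{(Z,\tau):Z(\bar\D)\subset U_j\}$. These sets are open and invariant under all the $\sigma_k$. By Lemma \ref{LemGap}, the sets $\cU_1,\dots,\cU_n$ cover $\cF(E)$. The operator $\sigma_j$ commutes with $P_d$, ${\bf T}$ and ${\bf S}$, and it fixes $Z^0$ and the $z$-axis. By (\ref{sym}) and uniqueness in (\ref{inteq}), we have $\cF\sigma_j=\sigma_j\cF$ on $\cU_j$.

Lemma \ref{LemFix} gives a fixed point $(Z,\tau)$ with $Z(\bar\D)\subset U_j\cap V_j$ for some $j\le n$. By (\ref{inteq}) it satisfies $Z_{\bar\zeta}=P_dA(Z)Z_\zeta$. At the points of $U_j\cap V_j$ the operator $A$ commutes with $\sigma_j$, so it preserves $V_j$. Hence $P_d$ can be omitted, and $Z$ solves (\ref{CR}).

The remaining properties are checked as in \cite{ST1}. By (T2), the curves $(\phi+tT_2Y_1)|_{b\D}$, $0\le t\le1$, lie on the three lines containing the sides of $\Delta$. Thus $Z(b\D)\cap\Sigma=\emptyset$. Moreover, $z|_{b\D}$ and $\phi|_{b\D}$ have the same winding number about every point off these lines. The area of a planar map of class $W^{1,p}$, $p>2$, is the integral of its winding number, so $\area(z)=1$. By (T1) the other coordinates have area zero.

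Finally, put $\xi=T_2Y_1(\tau)$, so that $\tau=\Lambda(z^0-\xi)$. Suppose that $\tau\in b\D$. Then $\phi(\tau)$ lies on the segment $[z^0,z^0-\xi]$ and on a side of $\Delta$. By (T2), the point $z^0$ lies on the line containing that side, which is false. Hence $\tau\in\D$ and $\phi(\tau)=z^0-\xi$, that is, $Z(\tau)=Z^0$. This proves Theorem \ref{ThDiscs}.

\section{The Schr\"odinger equation}\label{SecNLS}

We prove Theorem \ref{ThNLS} by approximating the flow with maps to which Corollary \ref{CorNS} applies. Let $\cH=L^2(\T)$, and let $v_k$ denote the Fourier coefficients of $v$. After rescaling time, the free evolution $W(t)$ multiplies $v_k$ by $e^{-2\pi ik^2t}$. We may assume that the coefficients of $F$ have compact support in $t$. For $v(t)=W(-t)u(t)$, the equation (\ref{NLS}) becomes
$$
\dot v=X(t,v):=-iW(-t)f(t,x,W(t)v),\qquad f=\partial_{\bar u}F .
$$
Since $W(T)$ is unitary, it suffices to consider the time $T$ map $\Phi$ of this equation.

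Suppose that (\ref{NS}) fails. The set $\Phi(\B)$ is bounded. So, after passing to a slightly smaller ball and perturbing $e$, we may assume that $v^0$ and $e$ are trigonometric polynomials. Note that (\ref{NS}) then fails for every map that is uniformly close enough to $\Phi$ on $\B$.

Write $H^s=H^s(\R,\cH)$ for the Sobolev spaces in the variable $t$. We use two known estimates. The first is due to Bourgain \cite{B1}:
\begin{equation}\label{L4}
\|W(t)v(t)\|_{L^4(\R\times\T)}\le C\|v\|_{H^{3/8}} .
\end{equation}
The second is a case of \cite[Lemma 2.1]{GTV}. If $\psi\in C_0^\infty(\R)$ equals 1 on $[-1,1]$ and $0<\delta\le1$, then
\begin{equation}\label{Duh}
\Big\|\psi(t/\delta)\int_0^th\Big\|_{H^{11/20}}\le C\delta^{1/20}\|h\|_{H^{-2/5}} .
\end{equation}

Let $\varphi_n$ be the Fej\'er kernel on $\T=[-1/2,1/2]$. Introduce the averaged Hamiltonian
$$
H_n(t,v)=\int_{\T^3}\varphi_n(s)\varphi_n(y)\,F\big(t,x+y,(W(t+s)v)(x)\big)\,dx\,dy\,ds .
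$$
It is a finite linear combination, with coefficients smooth in $t$, of sums of the form
\begin{equation}\label{res}
\sum v_{k_1}^{\epsilon_1}\cdots v_{k_d}^{\epsilon_d}
\quad\text{over}\quad
\sum_j\epsilon_jk_j=a,\quad \sum_j\epsilon_jk_j^2=b .
\end{equation}
Here $d\le4$, the integers $a,b$ and the signs $\epsilon_j$ are fixed, $v^+=v$, and $v^-=\bar v$. The corresponding multilinear sum of absolute values is a Fourier coefficient of a product of $d$ free waves on $\T^2$. By (\ref{L4}) it is bounded by a constant times the product of the $L^2$-norms. Thus (\ref{res}) and all its subsums are bounded polynomials on $\cH$, with a common bound.

\begin{lemma}\label{LemAv}
As $n\to\infty$, the trajectories of $H_n$ converge to those of $X$, uniformly for $t\in[0,T]$ and for initial data in $\B$.
\end{lemma}

\proof The vector field $X_n$ of $H_n$ is the average, with weight $\varphi_n(s)\varphi_n(y)$, of
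$$
X^{s,y}(t,v)=-iW(-t-s)f(t,x+y,W(t+s)v).
$$
For $v,w\in H^{2/5}$, a shift of the variable $t$ gives
$$
\int\<X^{s,y}(t,v(t)),w(t)\>\,dt
=-i\int\big\<f(t-s,x+y,W(t)v(t-s)),\,W(t)w(t-s)\big\>\,dt .
$$
Also $\|v(\cdot-s)-v\|_{H^{3/8}}\le C|s|^{1/40}\|v\|_{H^{2/5}}$. By (\ref{L4}) and H\"older's inequality, the maps $X^{s,y}:H^{2/5}\to H^{-2/5}$ are bounded and Lipschitz on bounded sets, uniformly in $(s,y)$. They tend to $X$ uniformly on bounded sets as $(s,y)\to0$. Hence the same is true for $X_n$ as $n\to\infty$.

The solution with $v(t_0)=v^*$ is given for $|t-t_0|\le\delta$ by the fixed point of
$$
v\mapsto\psi(t-t_0)v^*+\psi\Big(\frac{t-t_0}\delta\Big)\int_{t_0}^tX(t',v(t'))\,dt' .
$$
By (\ref{Duh}), this map and its analogues for $X_n$ are contractions with constant $1/2$ of the same ball in $H^{11/20}\subset C(\R,\cH)$. Here $\delta$ depends only on a bound for $\|v^*\|$. So the fixed points are uniformly Lipschitz in $v^*$ and converge uniformly as $n\to\infty$. Since the trajectories of $X$ starting in $\B$ are uniformly bounded, finitely many such steps cover $[0,T]$. \done

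We fix $n$ so large that (\ref{NS}) fails for the flow of $H_n$. Call a tuple $(k_1,\dots,k_d)$ in (\ref{res}) {\it unpaired} if $k_j\ne k_l$ whenever $\epsilon_j\ne\epsilon_l$.

\begin{lemma}\label{LemRes}
Fix $a$, $b$ and the signs. If $d\le3$, there are finitely many unpaired tuples. If $d=4$, each integer occurs in finitely many unpaired tuples.
\end{lemma}

\proof If all signs agree, then $\sum k_j^2=|b|$. Otherwise, for $d\le 3$, it suffices to consider the signs $(+,-)$ and $(+,+,-)$. In the first case $k_1-k_2=a\ne0$ and $k_1+k_2=b/a$. In the second case
$$
2(k_1-a)(k_2-a)=a^2-b .
$$
Both factors $k_1-a=k_3-k_2$ and $k_2-a=k_3-k_1$ are nonzero, so there are finitely many solutions. For $d=4$, fix one entry and apply the case $d=3$ to the other three. \done

Write $H_n=P+R$, where $R$ is the real part of the sum of all unpaired terms of degree 4. By Lemma \ref{LemRes} there is $N_0$ such that every monomial of $P$ is a product of factors $|v_k|^2$ and of factors $v_k^\pm$ with $|k|\le N_0$. Thus $P$ is invariant under independent rotations of the $v_k$ with $|k|>N_0$. We increase $N_0$ so that $v^0$ and $e$ have degree at most $N_0$.

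By Lemma \ref{LemRes} again, there are $N_0<N_1<\cdots$ such that an unpaired quadruple occurring in $R$ with one entry in $[-N_j,N_j]$ has all its entries in $[-N_{j+1},N_{j+1}]$. Let the block with number $0$ be $\{|k|\le N_0\}$, and let the block with number $j\ge1$ be $\{N_{j-1}<|k|\le N_j\}$. Grouping the terms by their lowest block, we get $R=\sum_{j\ge0}R_j$. The $R_j$ are uniformly bounded quartic forms, and $R_j$ involves only the blocks $j$ and $j+1$.

Let $\mu_j(v)$ be the sum of $|v_k|^2$ over the block $j$, and put $m_j=\mu_j+\mu_{j+1}$. Let $\chi$ be a smooth function equal to 0 on $[0,1]$ and to 1 on $[2,\infty)$. Let $\theta\in C_0^\infty(\R)$ be such that $\theta(\|v\|^2)=1$ within distance 1 of the trajectories of $H_n$ starting in $\B$. For $\eta>0$ put
$$
\tilde H=\theta(\|v\|^2)\Big(P+\sum_j\chi(m_j/\eta)R_j\Big).
$$
Near each point of the support the sum has $O(1/\eta)$ nonzero terms. So $\tilde H$ is smooth with bounded derivatives, and its time $T$ map $\tilde\Phi$ is a symplectomorphism with bounded derivative.

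The gradient of $(1-\chi(m_j/\eta))R_j$ lies in the blocks $j$ and $j+1$. It vanishes if $m_j>2\eta$, and its norm is at most $Cm_j^{3/2}$, with $C$ independent of $j$ and $\eta$. Hence, in the region where $\theta=1$,
\begin{equation}\label{cut}
\|\nabla(\tilde H-H_n)\|^2\le C\sum_{m_j\le2\eta}m_j^3\le C'\eta^2\|v\|^2 .
\end{equation}
By Gronwall's inequality we can fix $\eta$ so small that (\ref{NS}) fails for $\tilde\Phi$.

It remains to find a reflection system. For $l\ge1$, the rotation of the block $l$ preserves $P$, $\|v\|$, all the $m_j$, and all the $R_j$ except $R_{l-1}$ and $R_l$. Therefore $|\dot\mu_l|\le C(\mu_{l-1}+\mu_l+\mu_{l+1})$ along the flow of $\tilde H$. Since $\mu_0$ is bounded on the support of $\tilde H$, the functions
$$
\nu_j=2^{-j}+\sum_{l\ge1}2^{-|l-j|}\mu_l,\qquad j\ge1,
$$
satisfy $|\dot\nu_j|\le C_2\nu_j$, with $C_2$ independent of $j$. Also $m_j\le2\nu_j$.

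Put $\eta_1=\eta e^{-C_2T}/4$, and consider only those $j\ge1$ for which $2^{-j}<\eta_1$. In the block 0 choose an orthonormal basis beginning with $e$. Let $\sigma_j$ change the sign of all blocks with numbers greater than $j$. Define the non-negative diagonal operators $D_j$ by
$$
\|D_jv\|^2=\eta_1^{-1}\sum_{l\ge1}2^{-|l-j|}\mu_l .
$$
Then $\sum_j\|D_jv\|^2\le3\eta_1^{-1}\|v\|^2$, so we have a reflection system.

Suppose a trajectory of $\tilde H$ meets $U_j$ at some time in $[0,T]$. Then $\nu_j<2\eta_1$ at that time, so $m_j<\eta$ on all of $[0,T]$. On the open $\sigma_j$-invariant set $\{m_j<\eta\}$ the term with $R_j$ is absent from $\tilde H$. All other terms are invariant under $\sigma_j$, because the forms $R_l$ are even. Hence $\sigma_j$ takes our trajectory to a trajectory.

Thus both $\tilde\Phi$ and $\tilde\Phi^{-1}$ commute with $\sigma_j$ on $U_j$. Since $v^0\in U_j\cap V_j$, we also get $\tilde\Phi(v^0)\in V_j$. By Corollary \ref{CorNS}, the map $\tilde\Phi$ satisfies (\ref{NS}). This contradiction proves Theorem \ref{ThNLS}.

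\section{Why the difference?}

We close with some comments that are not used in the proofs.

In both equations, oscillations of arbitrarily high frequency act on the low modes through their mass. For (\ref{sys}) this is visible in (\ref{pass}). For (\ref{NLS}) it comes from the paired terms. A term $u^3\bar u$ can also change that mass at any frequency, through the resonances $(2k,2k,-k,3k)$.

What separates the two equations is the strength of the coupling between scales. For (\ref{NLS}), the terms that break the symmetry $\sigma_j$ are quartic in the size of the gap. By (\ref{cut}), they can be switched off at all gaps simultaneously. In Section \ref{SecMass} the scales are the fundamental domains of $g$, which accumulate at $x=0.2$. The coupling between them is quadratic, so the sum in (\ref{cut}) would be replaced by $\sum m_j$, which need not be small.

The coefficients in Theorem \ref{ThSq} depend on $t$ and $x$, and the variable speed $c$ is essential to our construction. We do not know whether a local equation with constant coefficients can squeeze a ball.

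\end{document}
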